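# Long-time existence implies convergence for graded Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_t$ be a mean curvature flow of closed, connected, graded Lagrangians in a compact Calabi–Yau $n$-fold. We prove that if the flow exists for all time, then it converges to a special Lagrangian integral cycle of a single phase, without passing to a subsequence. Nothing is assumed about curvature, or about the regularity or multiplicity of the limit. The Lagrangian angle converges uniformly, at rate $t^{-n/(n-2)}$ if $n\ge3$ and $e^{-\kappa\sqrt t}$ if $n=2$. These rates are optimal, up to the value of $\kappa$. For flows with surgeries we prove convergence to a sum of special Lagrangian cycles, as predicted by Joyce, and we show that the different phases separate in finite time.

## 1. Introduction

Let $M$ be a Calabi–Yau manifold of complex dimension $n\ge2$. Normalize its parallel holomorphic volume form $\Omega$ so that each $\operatorname{Re}(e^{-i\phi}\Omega)$ has comass one. A *graded Lagrangian* is a Lagrangian immersion $F:L\to M$ of a closed oriented manifold, together with a smooth function $\theta:L\to\mathbb R$ such that $F^*\Omega=e^{i\theta}d\mu$. Its mean curvature is $H=J\nabla\theta$, and mean curvature flow preserves graded Lagrangians [Sm, TY]. Write $Z(L)=\int_L\Omega$.

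A *special Lagrangian cycle of phase $\phi$* is a compactly supported integral $n$-cycle calibrated by $\operatorname{Re}(e^{-i\phi}\Omega)$. It may be singular and have multiplicities.

Thomas and Yau [TY] conjectured that the flow of a stable graded Lagrangian exists for all time and converges to a special Lagrangian. Finite-time singularities do occur in general [N2]. Joyce [J] therefore conjectured that a flow with surgeries exists for all time, for Floer-unobstructed initial data, and converges to a sum of special Lagrangian currents of phases $\phi_1>\dots>\phi_k$.

Each conjecture has an existence part and a convergence part. This paper concerns the convergence part: *if the flow exists for all time, does it converge, and to what?*

### Previous results

The best general result known to us is subsequential. By Neves's compactness theorem [N1, Proposition 5.1] (see [CL] for the almost calibrated case), there are times $t_j\to\infty$ along which the flow converges to a finite sum of special Lagrangian currents. This leaves open whether the limit depends on the sequence. It also leaves open whether a smooth connected flow can have several limiting phases, joined for all time by ever thinner necks.

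Convergence of the whole flow was known under additional hypotheses, including:

- convexity, for graphs (Smoczyk–Wang [SW]);
- closeness to a smooth special Lagrangian (H. Li [Li1]; see also the recent examples in [O]);
- symmetry (Thomas–Yau [TY], and Lotay–Oliveira [LO1, LO2], who treat circle-invariant surfaces and allow surgeries).

The limit can be singular. Su–Tsai–Wood [STW] constructed such flows for $n\ge3$. For $n=2$ they occur in [LO2], and Lee–Tsai [LT] determined their blow-up rate. So the Łojasiewicz–Simon inequality [Si], which needs a smooth limit, does not apply in general.

### Results

Fix a compact set $K\subset M$ and numbers $V,\Theta>0$. If $M$ is compact, take $K=M$. Let $\mathcal L$ be the class of graded Lagrangians in $K$ with $\operatorname{Vol}(L)\le V$ and $|\theta|\le\Theta$. Unless stated otherwise, constants depend only on $(M,K,V,\Theta)$. Put
$$r(t)=(1+t)^{-n/(n-2)}\quad(n\ge3),\qquad r(t)=e^{-\kappa\sqrt t}\quad(n=2),$$
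where $\kappa>0$ is such a constant. We write $L_t\to S$ if, as $t\to\infty$, the currents converge in the flat topology, the varifolds converge, and the images converge to $\operatorname{spt}S$ in Hausdorff distance.

**Theorem A.** *Let $L_t$, $0\le t<T\le\infty$, be a smooth mean curvature flow of connected graded Lagrangians in $K$, with $L_0\in\mathcal L$.*

*(a) For all $t<T$,*
$$\operatorname{osc}\theta_t\le Cr(t),\qquad \operatorname{Vol}(L_t)-|Z(L_0)|\le Cr(t)^2 .$$

*(b) If $T=\infty$, then $L_t\to S$, where $S$ is a nonzero special Lagrangian cycle of a single phase $\phi$, homologous to $L_0$. Moreover, for $t\ge1$,*
$$\sup|\theta_t-\phi|\le Cr(t),\qquad \int_t^\infty\|H\|_{L^2(L_s)}\,ds\le C\sqrt t\,r(t).$$

*(c) If the class $[L_0]\in H_n(M;\mathbb Z)$ contains no nonzero special Lagrangian cycle, then $T\le C$.*

For compact $M$, part (c) forces a singularity within a uniformly bounded time. The rates in (a) are optimal (Section 8).

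Joyce's flows are weakly continuous across a discrete set of singular times. We use the following precise form of this, which does not restrict the type of the singularities.

**Definition.** A *flow with surgeries* is a family $L_t$ of graded Lagrangians, possibly disconnected or empty, defined outside a locally finite set of *singular times*, such that:

1. between singular times it is a smooth mean curvature flow;
2. for every continuous function $g$ on $\mathbb R$ and every smooth $n$-form $\eta$ on $M$, the function $t\mapsto\int_{L_t}g(\theta)\,\eta$ extends continuously across the singular times.

**Theorem B.** *Let $L_t$, $0\le t<\infty$, be a flow with surgeries in $K$, possibly with infinitely many singular times, and let $L_0\in\mathcal L$. There are a time $T_0$ and phases $\phi_1>\dots>\phi_k$, with $k\geq 0$, such that for $t\ge T_0$ the flow splits into flows with surgeries*
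$$L_t=L_t^1\sqcup\dots\sqcup L_t^k .$$
*Each $L^j_t$ is a union of components of the domain. It satisfies*
$$\sup_{L^j_t}|\theta-\phi_j|\le Cr(t-T_0),\qquad L^j_t\to S_j,$$
*where $S_j$ is a nonzero special Lagrangian cycle of phase $\phi_j$. In particular the currents $L_t$ converge to $S_1+\dots+S_k$.*

If the Hamiltonian isotopy class contains a smooth special Lagrangian, we can identify the limit. Property (F) below is stated in Section 7. It holds whenever graded Floer cohomology is defined and $HF^0(S_0,S_0)\neq0$.

**Corollary C.** *Let $S_0$ be a closed, connected, embedded special Lagrangian with property (F). Let $L_t$, $0\le t<\infty$, be a smooth flow of embedded Lagrangians in $K$, with $L_0$ Hamiltonian isotopic to $S_0$. Then $L_t$ converges smoothly to $S_0$.*

We do not prove long-time existence, and we do not identify the $S_j$ with Harder–Narasimhan factors in a Fukaya category. Joyce also envisages flows that are singular during whole intervals of time, and these lie outside our definition.

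### Method

The starting point is an idea of Ghosh [G], who proved uniqueness of tangent flows in $\mathbb C^2$ when $H$ is bounded. Since $H=J\nabla\theta$, control of $H$ makes $\theta$ nearly constant on suitable pieces. Each piece is then almost calibrated, and Stokes' theorem compares it with competitors, whatever the multiplicity of the limit.

We have only $L^2$ control of $H$, so we take as pieces the sets $\{\theta>c\}$, slicing as in [N1]. Closing these sets up and applying Stokes' theorem shows that
$$P(c)=\int_{\{\theta>c\}}\Omega$$
is close to a fixed *finite* set whenever the level set $\{\theta=c\}$ is small (Section 3). We use this in two ways. A De Giorgi iteration in the variables $(c,t)$ shows that necks between different phases cannot persist (Section 4). A rearrangement argument gives a Łojasiewicz inequality that involves no model for the limit (Section 5).

## 2. Evolution identities

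Write $h=\|H\|_{L^2(L)}=\|\nabla\theta\|_{L^2(L)}$. Let $\nu=\theta_*\mu$ be the distribution of the angle, so that $\operatorname{spt}\nu=\theta(L)$.

Along a smooth flow, $\partial_t\theta=\Delta\theta$ and $\partial_t\,d\mu=-|H|^2d\mu$ [TY]. Hence, for $g\in C^2(\mathbb R)$ and $t_1<t_2$,
$$\int g\,d\nu_{t_1}-\int g\,d\nu_{t_2}=\int_{t_1}^{t_2}\!\!\int_{L_t}(g''+g)(\theta)\,|H|^2\,d\mu\,dt. \tag{2.1}$$

Now consider a flow with surgeries in $K$. Condition 2, applied to $g(\theta)e^{-i\theta}$ and $\eta=\psi\Omega$, shows that $\int\psi\,g(\theta)\,d\mu_t$ is continuous in $t$. At a singular time, such integrals and the measure $\nu_t$ mean their limiting values.

It follows that (2.1) holds across singular times. It holds first for $g=1$, which gives
$$\operatorname{Vol}(L_{t_1})-\operatorname{Vol}(L_{t_2})=\int_{t_1}^{t_2}h^2\,dt,$$
and then for every $g$. Taking $g=\operatorname{dist}(\cdot,I)^3$ shows that if $\theta$ takes values in a closed interval $I$ at one time, then it does so at all later times. Thus the class $\mathcal L$ is preserved. Also $Z(L_t)$ is constant, by Stokes' theorem and condition 2.

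From now on, *flow* means a flow with surgeries in $\mathcal L$. A time is *regular* if it is not singular.

Fix a compact smooth domain $N\subset M$ containing $K$ in its interior, and embed $N$ isometrically in some $\mathbb R^D$. Put $\Psi_{x,s}(x')=(4\pi s)^{-n/2}e^{-|x'-x|^2/4s}$. We need a standard consequence of Huisken's monotonicity formula [H].

**Lemma 2.1.** *Let a flow be defined on $[t-s,t]$, where $0<s\le1$ and $t$ is regular. Let $p\in L_t$ have image $x$, and let $g\ge0$ be convex and $C^2$. Then*
$$g(\theta_t(p))\le C\int_{L_{t-s}}g(\theta)\,\Psi_{x,s}\,d\mu .$$

*Proof.* The mean curvature in $\mathbb R^D$ is $H+b$, with $|b|\le C$. The function $v=g(\theta)$ satisfies $(\partial_\tau-\Delta)v\le0$. Put $\Psi=\Psi_{x,t-\tau}$ and $\xi=H-(D\log\Psi)^\perp$. Huisken's computation gives
$$\frac d{d\tau}\int_{L_\tau} v\Psi\,d\mu=\int_{L_\tau}\big[(\partial_\tau-\Delta)v-v\,\langle\xi+b,\xi\rangle\big]\Psi\,d\mu\le\frac{\sup|b|^2}{4}\int_{L_\tau} v\Psi\,d\mu .$$
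The integral is continuous across singular times, and its limit as $\tau\uparrow t$ is at least $v(p)$. ∎

## 3. The period curve

Let $\beta=(n-1)/n$. For $L\in\mathcal L$ and $c\in\mathbb R$, define
$$P(c)=\int_{\{\theta>c\}}F^*\Omega=\int_{(c,\infty)}e^{is}\,d\nu(s).$$
For a regular value $c$ of $\theta$, let $a(c)$ be the $(n-1)$-volume of $\{\theta=c\}\subset L$. Values that are not attained count as regular, with $a(c)=0$.

**Lemma 3.1.** *There is a finite set $\mathcal P\subset\mathbb C$ containing $0$ such that, for every $L\in\mathcal L$ and every regular value $c$,*
$$\operatorname{dist}(P(c),\mathcal P)^\beta\le C\,a(c). \tag{3.1}$$
*In particular $Z(L)\in\mathcal P$.*

*Proof.* Let $\mathcal P$ be the set of numbers $Q(\Omega)$, where $Q$ is an integral $n$-cycle in $N$ of mass $\mathbf M(Q)\le V+1$. The real homology classes of these cycles lie in the integral lattice of $H_n(N;\mathbb R)$. They also form a bounded set, as one sees by pairing with closed forms that represent a basis of $H^n(N;\mathbb R)$. Since $\Omega$ is closed, $\mathcal P$ is finite.

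The Federer–Fleming isoperimetric inequality [F, 4.4.2] gives $a_0>0$ with the following property. Every integral $(n-1)$-cycle $B$ in $N$ with $\mathbf M(B)\le a_0$ bounds an integral current $R$ in $N$ with $\mathbf M(R)\le C\mathbf M(B)^{1/\beta}\le1$.

Let $A$ be the pushforward by $F$ of the oriented domain $\{\theta>c\}$. Then $\mathbf M(\partial A)\le a(c)$. If $a(c)\le a_0$, choose $R$ as above with $\partial R=\partial A$. Then $(A-R)(\Omega)\in\mathcal P$, and
$$|P(c)-(A-R)(\Omega)|=|R(\Omega)|\le\mathbf M(R)\le Ca(c)^{1/\beta}.$$
If $a(c)>a_0$, then (3.1) follows from $|P(c)|\le V$ and $0\in\mathcal P$. ∎

Enlarge $\mathcal P$ if necessary so that it has at least two points. Let $d_0>0$ be the least distance between distinct points of $\mathcal P$. Define the finite set of phases
$$\Phi=\{\phi\in[-\Theta,\Theta]:\ z-z'\in(0,\infty)\,e^{i\phi}\text{ for some }z,z'\in\mathcal P\}.$$

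Sard's theorem, the coarea formula and (3.1) give, for every interval $I$,
$$\int_I\operatorname{dist}(P(c),\mathcal P)^\beta dc\le C\int_{\{\theta\in I\}}|H|\,d\mu\le C\,\nu(I)^{1/2}\Big(\int_{\{\theta\in I\}}|H|^2d\mu\Big)^{1/2}. \tag{3.2}$$
We also use an elementary fact, valid for the curve $P$ of any finite measure $\nu$. If $c<c'\le c+1$, then
$$\tfrac12\,\nu\big((c,c']\big)\le|P(c)-P(c')|\le\nu\big((c,c']\big). \tag{3.3}$$

## 4. Different phases separate

For a flow, write $P(c,t)$ for the period curve of $\nu_t$. The next lemma shows that if $P$ stays near one point of $\mathcal P$ over a range of angles, then the middle of that range is not attained at all.

**Lemma 4.1.** *For each $\ell\in(0,\frac14]$ there is $\varepsilon_\ell>0$ with the following property. Suppose a flow on $[-2,2]$, a point $z\in\mathcal P$ and a number $c_0$ satisfy*
$$|P(c,t)-z|\le\varepsilon_\ell\qquad\text{for }|c-c_0|\le2\ell,\ |t|\le2 .$$
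*Then $\nu_t\big((c_0-\ell,c_0+\ell)\big)=0$ for $|t|\le1$.*

*Proof.* Constants in this proof may depend on $\ell$. Take $\varepsilon_\ell<d_0/2$, so that $\operatorname{dist}(P,\mathcal P)=|P-z|$ on the given rectangle. Define
$$e(c,t)=\operatorname{Im}\big(e^{-ic}(P(c,t)-z)\big)=\int\sin\big((s-c)_+\big)\,d\nu_t(s)-\operatorname{Im}(e^{-ic}z).$$
This function is continuous in $(c,t)$.

*Step 1: two identities.* For $\chi\in C_c^\infty(\mathbb R)$, the function $g(s)=\int_{-\infty}^s\chi(c)\sin(s-c)\,dc$ is the unique solution of $g''+g=\chi$ that vanishes near $-\infty$. Apply this with $\chi''+\chi$ in place of $\chi$, and note that $\operatorname{Im}(e^{-ic}z)$ is annihilated by $\partial_c^2+1$. We get
$$\int(\chi''+\chi)(c)\,e(c,t)\,dc=\int\chi\,d\nu_t. \tag{4.1}$$
Inserting $g$ into (2.1) gives
$$\int\chi(c)\big(e(c,t_1)-e(c,t_2)\big)\,dc=\int_{t_1}^{t_2}\!\!\int_{L_t}\chi(\theta)|H|^2\,d\mu\,dt. \tag{4.2}$$
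In particular, $e(c,t)$ is nonincreasing in $t$ for every $c$.

*Step 2: an integral estimate.* For $k\ge0$ put
$$I_k=\{|c-c_0|\le\ell(1+2^{-k})\},\qquad I_k'=\{|c-c_0|\le\ell(1+\tfrac34 2^{-k})\},$$
$$U_k=\{|t|\le1+2^{-k}\},\qquad E_k=\max_{I_k\times U_k}|e| .$$
Then $I_{k+1}\subset I_k'\subset I_k$ and $E_0\le\varepsilon_\ell$. Choose $0\le\chi\le1$ supported in $I_k$, equal to $1$ on $I_k'$, with $|\chi''|\le C4^k$. By (4.1) and (4.2),
$$\sup_{t\in U_k}\nu_t(I_k')\le C4^kE_k,\qquad \int_{U_k}\int_{\{\theta\in I_k'\}}|H|^2\,d\mu\,dt\le CE_k .$$
Integrating (3.2) in time and using Cauchy–Schwarz, we obtain
$$\int_{U_k}\int_{I_k'}|P-z|^\beta\,dc\,dt\le C2^kE_k. \tag{4.3}$$

*Step 3: a pointwise estimate.* Each of the two components of $U_k\setminus U_{k+1}$ has length $2^{-k-1}$. By (4.3), each contains a time $t$ with
$$\int_{I_k'}|P(c,t)-z|^\beta dc\le C4^kE_k .$$
Call these times $t^-<t^+$, and let $t$ be either one.

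Each of the two components of $I_k'\setminus I_{k+1}$ has length $\ell2^{-k-2}$. So there are points $c^-<c^+$, one in each component, with
$$|P(c^\pm,t)-z|\le R_k:=(C8^kE_k)^{1/\beta}.$$
The first inequality of (3.3) gives $\nu_t((c^-,c^+])\le4R_k$. The second then gives $|P(c,t)-z|\le5R_k$ for all $c\in I_{k+1}$.

Hence $|e(c,t^\pm)|\le5R_k$ on $I_{k+1}$. Since $e$ is monotone in time, the same bound holds for all $t\in[t^-,t^+]\supset U_{k+1}$. Write $1/\beta=1+\gamma$, where $\gamma=1/(n-1)\le1$. We have shown
$$E_{k+1}\le C_1\,64^k\,E_k^{1+\gamma}.$$

*Step 4: iteration.* If $\varepsilon_\ell\le C_1^{-1/\gamma}64^{-1/\gamma^2}$, induction gives $E_k\le64^{-k/\gamma}E_0\to0$. Thus $e=0$ for $|c-c_0|\le\ell$ and $|t|\le1$. The conclusion follows from (4.1). ∎

**Proposition 4.2.** *For every $\delta>0$ there is $\varepsilon(\delta)>0$ with the following property. If a flow on $[t_0-2,t_0+2]$ satisfies*
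$$\operatorname{Vol}(L_{t_0-2})-\operatorname{Vol}(L_{t_0+2})\le\varepsilon(\delta),$$
*then every point of $\operatorname{spt}\nu_{t_0}$ is at distance less than $\delta$ from $\Phi$.*

*Proof.* Suppose not. Then there are flows $L^j$ on $[-2,2]$ with $\int_{-2}^2h^2dt\to0$, and points $c_j\in\operatorname{spt}\nu_0^j$ with $\operatorname{dist}(c_j,\Phi)\ge\delta$. After passing to a subsequence, $c_j\to c_*\notin\Phi$ and $\nu_0^j\to\nu$ weakly on $[-\Theta,\Theta]$. By (2.1),
$$\nu^j_{t_j}\to\nu\quad\text{for every sequence }t_j\in[-2,2]. \tag{4.4}$$
Let $P$ be the period curve of $\nu$. Then $P^j(c,t_j)\to P(c)$ whenever $c$ is not an atom of $\nu$.

We first show that $\operatorname{spt}\nu\subset\Phi$. Choose regular times $t_j$ at which $h\to0$. By (3.2) and Fatou's lemma, $P(c)\in\mathcal P$ for almost every $c$. By right continuity, this holds for every $c$.

By (3.3), each interval $(c,c']$ of length at most $1$ therefore has $\nu$-measure either $0$ or at least $d_0$. So every $\phi\in\operatorname{spt}\nu$ is an atom. The number $\nu(\{\phi\})e^{i\phi}=P(\phi-)-P(\phi)$ is a difference of two points of $\mathcal P$, and hence $\phi\in\Phi$.

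Now choose $\ell\le\frac14$ so that $I=[c_*-2\ell,c_*+2\ell]$ misses $\Phi$. Then $\nu(I)=0$. Put $z=P(c_*)\in\mathcal P$. By (4.4), for every sequence $t_j\in[-2,2]$,
$$\sup_{c\in I}|P^j(c,t_j)-z|\le|P^j(c_*,t_j)-z|+\nu^j_{t_j}(I)\longrightarrow0 .$$
So $P^j\to z$ uniformly on $I\times[-2,2]$. For large $j$, Lemma 4.1 gives $\nu_0^j((c_*-\ell,c_*+\ell))=0$. This contradicts $c_j\in\operatorname{spt}\nu_0^j$ and $c_j\to c_*$. ∎

## 5. A Łojasiewicz inequality

For $y>0$ put
$$G(y)=y^{-(n-2)/n}\quad(n\ge3),\qquad G(y)=\log(2+1/y)\quad(n=2).$$
The function $G$ is positive and decreasing, and $G(\lambda y)\le C_\lambda G(y)$ for each $\lambda>0$. It satisfies
$$\int_0^V(s+y)^{-2\beta}ds\le CG(y). \tag{5.1}$$

**Proposition 5.1.** *There is $\delta_0>0$ with the following property. Let $L\in\mathcal L$ be nonempty, and suppose $|\theta-\phi|\le\delta_0$ on $L$ for some $\phi\in\Phi$. Then $Z(L)\in(0,\infty)e^{i\phi}$, and the excess*
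$$W=\operatorname{Vol}(L)-|Z(L)|=\int_L\big(1-\cos(\theta-\phi)\big)\,d\mu$$
*either vanishes or satisfies*
$$W\le C\,G(\sqrt W)\int_L|H|^2d\mu. \tag{5.2}$$

For $n\ge3$, this says $W^{(3n-2)/(2n)}\le C\int_L|H|^2d\mu$.

*Proof.* Since $\Phi$ is finite, we may fix $\phi$. Replace $\Omega$, $\theta$, $\mathcal P$ by $e^{-i\phi}\Omega$, $\theta-\phi$, $e^{-i\phi}\mathcal P$, so that $\phi=0$.

Choose $\delta_0\le1$ so that $|\operatorname{Im}z|\ge2V\delta_0$ for every non-real $z\in\mathcal P$. Since $|\operatorname{Im}P(c)|\le V\delta_0$, every non-real point of $\mathcal P$ is at distance at least $V\delta_0$ from every $P(c)$. The number $Z=Z(L)$ lies in $\mathcal P$ and is a value of $P$, so it is real. It is positive because $\cos\theta\ge\frac12$. Thus $d_0\le Z\le V$ and $\int\sin\theta\,d\mu=0$.

Assume $W>0$. Let $dm=\cos\theta\,d\mu$, a measure of total mass $Z$. Write $P=X+iY$, so that
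$$X(c)=m(\{\theta>c\}),\qquad Y(c)=\int_{\{\theta>c\}}\tan\theta\,dm .$$
Put $y=Y(0)=\frac12\int|\tan\theta|\,dm$. Then $0<y\le V$.

*Step 1: a lower bound for level sets.* For $c\ge0$, the $m$-average of $\tan\theta$ on $\{\theta>c\}$, if this set is nonempty, is at least its average on $\{\theta>0\}$. Hence $Y(c)\ge yX(c)/Z$.

For $c<0$ we have $Y(c)=\int_{\{\theta\le c\}}|\tan\theta|\,dm$. The same reasoning gives $Y(c)\ge y(Z-X(c))/Z$.

Define, for $x\in[0,Z]$,
$$w(x)=\operatorname{dist}(x,\mathcal P\cap\mathbb R)+\frac yZ\min(x,Z-x).$$
Then $0<w\le2V$ on $(0,Z)$. The bounds just proved give
$$\operatorname{dist}(P(c),\mathcal P)\ge\min\big(V\delta_0,\tfrac12w(X(c))\big)\ge\tfrac{\delta_0}2\,w(X(c)).$$
By Lemma 3.1, for every regular value $c$,
$$w(X(c))^\beta\le Ca(c). \tag{5.3}$$

*Step 2: rearrangement.* For $0<x<Z$ let $u(x)=\inf\{c:X(c)\le x\}$. This is the nonincreasing rearrangement of $\theta$ with respect to $m$, so
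$$\int_0^Z\tan u\,dx=0,\qquad\int_0^Z|u|\,dx\le2y,\qquad W\le\int_0^Zu^2dx. \tag{5.4}$$
We claim that, for $0<x_1<x_2<Z$,
$$\big(u(x_1)-u(x_2)\big)^2\le Ch^2\int_{x_1}^{x_2}w^{-2\beta}dx. \tag{5.5}$$

Let $c\in(u(x_2),u(x_1))$ be a regular value. Then $x_1<X(c)\le x_2$. The function $X$ is smooth near $c$, and
$$-X'(c)=\cos c\int_{\{\theta=c\}}|\nabla\theta|^{-1}.$$
Put $f(c)=\int_{\{\theta=c\}}|\nabla\theta|$. Cauchy–Schwarz gives $a(c)^2\le2f(c)|X'(c)|$. With (5.3), this yields
$$1\le C\,f(c)^{1/2}\,\big(|X'(c)|\,w(X(c))^{-2\beta}\big)^{1/2}.$$

The regular values form an open set of full measure. Integrate the last inequality over those in $(u(x_2),u(x_1))$, and apply Cauchy–Schwarz. The coarea formula gives $\int f\,dc\le h^2$. Since $X$ is monotone, changing variables on each interval of regular values gives
$$\int|X'|\,w(X)^{-2\beta}dc\le\int_{x_1}^{x_2}w^{-2\beta}dx.$$
This proves (5.5).

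*Step 3: two bounds for $W$.* Let $\sigma=d_0/3$. Since $0,Z\in\mathcal P$, we have $w(x)\ge x$ on $(0,\sigma]$ and $w(x)\ge Z-x$ on $[Z-\sigma,Z)$. By (5.5), Fubini's theorem and $\beta<1$,
$$\int_0^\sigma\big(u-u(\sigma)\big)^2dx+\int_{Z-\sigma}^Z\big(u-u(Z-\sigma)\big)^2dx\le Ch^2\int_0^\sigma s^{1-2\beta}ds\le Ch^2. \tag{5.6}$$
On $[\sigma,Z-\sigma]$ we have $w(x)\ge\operatorname{dist}(x,\mathcal P\cap\mathbb R)+\sigma y/V$. Since $\mathcal P$ is finite, (5.1) and (5.5) give
$$\big(u(\sigma)-u(Z-\sigma)\big)^2\le Ch^2G(y).$$
Together with (5.6) and $G(y)\ge G(V)$, this shows $\int_0^Z(u-u(\sigma))^2dx\le Ch^2G(y)$. The function $\tan u$ has mean zero, and $\tan$ is Lipschitz on $[-1,1]$. Therefore
$$W\le\int_0^Z\tan^2u\,dx\le\int_0^Z\big(\tan u-\tan u(\sigma)\big)^2dx\le Ch^2G(y). \tag{5.7}$$

Next, $u$ is monotone and $\int|u|\le2y$, so $|u|\le2y/\sigma$ on $[\sigma,Z-\sigma]$. Combining this with (5.4) and (5.6), we get
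$$W\le C_2(y^2+h^2). \tag{5.8}$$

If $W\le2C_2h^2$, then (5.2) holds because $G(\sqrt W)\ge G(\sqrt V)$. Otherwise (5.8) gives $y^2\ge W/(2C_2)$, and (5.2) follows from (5.7). ∎

Decrease $\delta_0$ so that the intervals $[\phi-\delta_0,\phi+\delta_0]$, $\phi\in\Phi$, are pairwise disjoint. Let $\varepsilon=\varepsilon(\delta_0)$ be given by Proposition 4.2.

## 6. Convergence

We use the Federer–Fleming compactness theorem in the following form [F, 4.2.17, 4.4.2]. A sequence of integral $n$-cycles in $K$ with bounded mass has a subsequence that converges in the flat topology to an integral cycle. All but finitely many terms of this subsequence are homologous in $N$ to the limit.

**Proposition 6.1.** *Let $L_t$, $0\le t<T$, be a flow with $L_0$ nonempty and $|\theta_0-\phi|\le\delta_0$ for some $\phi\in\Phi$. Then*
$$W(t)\le Cr(t)^2,\qquad\sup|\theta_t-\phi|\le Cr(t).$$
*If $T=\infty$, then $\int_t^\infty h\,ds\le C\sqrt t\,r(t)$ for $t\ge1$, and $L_t\to S$. Here $S$ is a nonzero special Lagrangian cycle of phase $\phi$, homologous to $L_t$ for large $t$.*

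*Proof.* The bound $|\theta_t-\phi|\le\delta_0$ persists, and $Z=Z(L_t)$ is constant and nonzero. So Proposition 5.1 applies at every regular time. The function $W$ is continuous and nonincreasing, with $W\le V$, and $W'=-h^2$ at regular times.

*Decay.* It suffices to bound $W$ while it is positive. For $n\ge3$, (5.2) gives $\big(W^{-(n-2)/(2n)}\big)'\ge1/C$. For $n=2$, put $\Lambda=\log(2+W^{-1/2})$. Then
$$\Lambda'=\frac{h^2}{2W(1+2\sqrt W)}\ge\frac1{C\Lambda},$$
so $\Lambda\ge\kappa\sqrt t$ for some constant $\kappa>0$. This is the $\kappa$ in the definition of $r$. In both cases $W\le Cr^2$.

For $t\ge1$, Lemma 2.1 with $g(\theta)=(\theta-\phi)^2$ and $s=1$ gives
$$\sup|\theta_t-\phi|^2\le CW(t-1)\le Cr(t)^2.$$
For $t\le1$ the bound is trivial.

*Convergence of currents.* Let $T=\infty$. Cauchy–Schwarz gives
$$\int_t^{2t}h\,ds\le\sqrt{tW(t)}\le C\sqrt t\,r(t).$$
Summing over the intervals $[2^kt,2^{k+1}t]$ gives the stated bound on $\int_t^\infty h\,ds$.

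For a smooth $n$-form $\eta$, Cartan's formula gives $\frac d{dt}\int_{L_t}\eta=\int_{L_t}\iota_Hd\eta$. By continuity at singular times,
$$\Big|\int_{L_{t_2}}\eta-\int_{L_{t_1}}\eta\Big|\le\sqrt V\,\sup_K|d\eta|\int_{t_1}^{t_2}h\,dt .$$
So $L_t$ has a weak limit $S$ as $t\to\infty$. By the compactness theorem, $S$ is an integral cycle, the convergence is flat, and $L_t$ is homologous to $S$ for large $t$. Moreover,
$$\mathbf M(S)\le\lim_{t\to\infty}\operatorname{Vol}(L_t)=|Z|=S\big(\operatorname{Re}(e^{-i\phi}\Omega)\big)\le\mathbf M(S). \tag{6.1}$$
Hence $S$ is calibrated and nonzero.

*Convergence of varifolds.* Since $\cos(\theta-\phi)>0$, sheets of $L_t$ cannot cancel, and the mass of the current $L_t$ is $\operatorname{Vol}(L_t)$. By (6.1), the masses converge to $\mathbf M(S)$. Weak convergence together with convergence of mass implies varifold convergence, by Reshetnyak's continuity theorem [AFP, Theorem 2.39].

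*Convergence of images.* By convergence of the measures, every ball centred on $\operatorname{spt}S$ meets $L_t$ for all large $t$. Conversely, let $x_j$ lie in the image of $L_{t_j}$, with $t_j\to\infty$ and $x_j\to x$. Lemma 2.1 with $g=1$ gives, in the limit,
$$1\le C\int\Psi_{x,s}\,d\|S\|\qquad\text{for all }0<s\le1 .$$
If $x\notin\operatorname{spt}S$, the right side would tend to $0$ as $s\to0$. So $x\in\operatorname{spt}S$. Since $K$ is compact, Hausdorff convergence follows. ∎

**Proof of Theorem A.** Fix an integer $q>V/\varepsilon$. If $T\le4q$, then (a) and (c) hold trivially for large $C$.

Suppose $T>4q$. On one of the intervals $[4j,4j+4]$, $0\le j<q$, the volume drops by at most $\varepsilon$. Let $t_0\le4q$ be its midpoint. By Proposition 4.2, $\theta(L_{t_0})$ lies in the $\delta_0$-neighbourhood of $\Phi$. Since $L_{t_0}$ is connected, $|\theta_{t_0}-\phi|\le\delta_0$ for a single $\phi\in\Phi$.

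Apply Proposition 6.1 starting at time $t_0$. We have $r(t-t_0)\le Cr(t)$ for $t\ge t_0$, and the contribution of the bounded interval $[0,t_0+1]$ is absorbed into $C$. This proves (a) and (b).

Suppose (c) fails. Then there are flows $L^j$ whose classes contain no nonzero special Lagrangian cycle, and which are defined at times $t_j\to\infty$. By the above, for large $j$ we have $Z(L^j)\in(0,\infty)e^{i\phi_j}$ with $\phi_j\in\Phi$. Since $\Phi$ and $\mathcal P$ are finite, we may assume that $\phi_j=\phi$ and $Z(L^j)=Z$ do not depend on $j$.

By (a), $\operatorname{Vol}(L^j_{t_j})\to|Z|$. A subsequence of $L^j_{t_j}$ converges to an integral cycle $S$. As in (6.1), $S$ is a nonzero special Lagrangian cycle. It is homologous to $L^j_0$ for large $j$ in the subsequence, which is a contradiction. ∎

**Proof of Theorem B.** The volume is nonincreasing and nonnegative. So there is a regular time $T_0\ge2$ such that $\operatorname{Vol}(L_{t-2})-\operatorname{Vol}(L_{t+2})\le\varepsilon$ for all $t\ge T_0$. By Proposition 4.2, at each regular $t\ge T_0$ the domain of $L_t$ is the disjoint union of the open and closed sets
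$$L_t^\phi=\{|\theta_t-\phi|\le\delta_0\},\qquad\phi\in\Phi .$$

Between singular times, each $L_t^\phi$ is a fixed union of components, because $\theta$ is continuous in $t$. Let $\chi$ be a continuous function equal to $1$ on $[\phi-\delta_0,\phi+\delta_0]$ and to $0$ on the other such intervals. Then
$$\int_{L_t^\phi}g(\theta)\,\eta=\int_{L_t}(\chi g)(\theta)\,\eta,$$
which extends continuously across singular times. So each $L^\phi_t$ is a flow.

Those flows that are empty at time $T_0$ stay empty, since volume does not increase. Apply Proposition 6.1 to each of the others. ∎

## 7. Identifying the limit

Let two graded Lagrangians $L,L'$ meet transversally at $p$. Let $\alpha_1,\dots,\alpha_n\in(0,\pi)$ be the characteristic angles from $T_pL$ to $T_pL'$. The Floer degree of $p$ is [J, §2.5]
$$\deg_{L,L'}(p)=\frac1\pi\big(\alpha_1+\dots+\alpha_n+\theta_L(p)-\theta_{L'}(p)\big). \tag{7.1}$$
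The hypothesis of Corollary C is the following.

**(F)** Whenever $L$ and $L'$ are transverse and both are obtained from $S_0$ by Hamiltonian isotopy, with gradings carried along continuously, there is $p\in L\cap L'$ with $\deg_{L,L'}(p)=0$.

This follows from Hamiltonian invariance of graded Floer cohomology when $HF^0(S_0,S_0)\ne0$. It holds, for example, when $S_0$ is exact in a Liouville manifold [Se].

The proof below follows the Thomas–Yau uniqueness argument [TY]. The perturbation by a solution of a Poisson equation is an idea of Y. Li [Li2]; see also [LS].

**Proof of Corollary C.** Grade $S_0$ by a constant $\phi_0$, and carry this grading to $L_0$. Choose $V$ and $\Theta$ so that $L_0\in\mathcal L$. The $L_t$ are embedded and move with velocity $J\nabla\theta$, so each is obtained from $S_0$ by a graded Hamiltonian isotopy. Let $S$ and $\phi$ be given by Theorem A.

We claim that $S_0\subset\operatorname{spt}S$. If not, choose concentric balls $B'\Subset B$ centred on $S_0$, with $\overline B\cap\operatorname{spt}S=\emptyset$. By Hausdorff convergence, $L_t$ misses $\overline B$ for large $t$.

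Since $S_0$ is connected, there is $\psi\in C^\infty(S_0)$ with $\Delta\psi=1$ outside $B'$. Let $S^\tau$ be a Hamiltonian deformation of $S_0$ with initial normal velocity $J\nabla\psi$. Its angle is $\phi_0+\tau\Delta\psi+O(\tau^2)$.

Fix a small $\tau\neq0$, positive if $\phi_0\ge\phi$ and negative otherwise. On $S^\tau\setminus B$, the function $\theta_{S^\tau}-\phi$ then has one sign and absolute value at least $|\tau|/2$. Fix a large $t$ with $\sup|\theta_t-\phi|<|\tau|/4$. After an arbitrarily small further Hamiltonian perturbation, $S^\tau$ is transverse to $L_t$, and $\theta_{S^\tau}-\theta_t$ has the same strict sign at every intersection point.

By (7.1), for one ordering of the pair $S^\tau,L_t$, all intersection points have positive degree. This contradicts (F) and proves the claim.

A calibrated integral cycle has density at least one at every point of its support. Hence $\|S\|\ge\mathcal H^n\llcorner S_0$. Both measures have total mass $|Z(S_0)|$, so they are equal.

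Thus $L_t$ converges to the smooth embedded submanifold $S_0$ with multiplicity one. At a small fixed scale, its Gaussian density ratios are therefore at most $1+\varepsilon'$ for all centres and all large $t$, where $\varepsilon'>0$ is as small as we like. White's local regularity theorem [W] then bounds the second fundamental form and its derivatives uniformly for large $t$. So the convergence is smooth. ∎

## 8. The rates are optimal

Consider a flow as in Theorem A(b), normalized so that $\phi=0$. Then $0$ lies in the range of $\theta_t$ for all $t$. The quantity $\int_{L_t}|\sin\theta|\,d\mu$ is at most $V\operatorname{osc}\theta_t$. By Cauchy–Schwarz, it is also at most $\sqrt{2VW(t)}$. So it suffices to bound this quantity from below in examples.

**The case $n\ge3$.** The Main Theorem of [STW] gives smooth immortal flows in flat tori that converge to the union of two special Lagrangian tori. The two tori are joined by one neck. After rescaling by $\lambda(t)^{-1}$, where $\lambda(t)\asymp t^{-1/(n-2)}$, the neck converges smoothly to a Lawlor neck.

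The waist of a Lawlor neck of phase $0$ bounds a solid ellipsoid in a Lagrangian plane of phase $\pm\pi/2$. This can be read off from the formulas in [J, §2.2]. Hence $L_t$ contains a separating sphere that bounds a disc $D_t$ in $M$ with
$$\Big|\int_{D_t}\operatorname{Im}\Omega\Big|\asymp\operatorname{Vol}(D_t)\asymp\lambda(t)^n .$$

Cap off one half of $L_t$ with $D_t$. The integral of $\operatorname{Im}\Omega$ over the resulting cycle tends to $0$ and lies in a finite set, so it vanishes for large $t$. Therefore
$$\int_{L_t}|\sin\theta|\,d\mu\ge\lambda(t)^n/C\ge t^{-n/(n-2)}/C .$$

**The case $n=2$.** The flows in [LT, Theorem 1.1] are circle-invariant spheres in a Gibbons–Hawking space. Their second fundamental forms satisfy $\max|A|\le e^{C\sqrt t}$ for large $t$. The quotient of $L_t$ is a concave planar graph with fixed endpoints on the horizontal axis, and $\theta$ is its tangent angle. The graph passes at a distance $d(t)\to0$ from a fixed point $p$ of the action lying on that axis.

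Near $p$ the Gibbons–Hawking potential is $U=(2|x-p|)^{-1}+\text{(smooth)}$. The curvature vector in $M$ of a circle orbit is $\frac12\nabla\log U$. Over the point of the graph nearest to $p$, its component normal to $L_t$ has length comparable to $d(t)^{-1/2}$. Hence $d(t)^{-1/2}\le C\max|A|$.

The graph reaches height at least $d(t)$, and $d\mu$ projects to a constant multiple of arc length. So, for large $t$,
$$\int_{L_t}|\sin\theta|\,d\mu\ge d(t)/C\ge e^{-C'\sqrt t}.$$

Thus neither rate in Theorem A(a) can be improved, apart from the values of $C$ and $\kappa$.
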